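\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathbb O}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tY}{\widetilde{\mathcal Y}}
\newcommand{\hY}{\widehat{\mathcal Y}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
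\newcommand{\cR}{\mathcal R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fw}{\mathfrak w}
\newcommand{\frsl}{\mathfrak{sl}}
\newcommand{\frgl}{\mathfrak{gl}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sD}{\mathsf D}
\newcommand{\sM}{\mathsf M}
\newcommand{\sW}{\mathsf W}
\newcommand{\sv}{\mathsf v}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\mix}{\mathrm{mix}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Symplectic and combinatorial Khovanov--Rozansky homology agree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manolescu's conjecture that the symplectic $\frsl(n)$ homology of a link is its Khovanov--Rozansky homology with the bigrading collapsed. The isomorphism holds for every $n\geq 2$ and over the integers. After a hyperk\"ahler rotation, the monodromy which defines the symplectic theory extends to the cotangent bundle of a flag variety, where it has an explicit generating function. This identifies the Floer cohomology with a microstalk of a constructible sheaf. We compute the microstalk in terms of foams, using parity sheaves and the degrading functor of Achar and Riche.
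\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For each $n\geq 2$, Khovanov and Rozansky attach to an oriented link $L$ a bigraded homology theory $H_n(L)$ which categorifies the quantum $\frsl(n)$ polynomial \cite{KR}. Their construction is rational, and foams provide a version over the integers \cite{QR,RoW}. A second family of invariants comes from symplectic geometry. Seidel and Smith \cite{SS} for $n=2$, and Manolescu \cite{Man} for all $n$, present $L$ as the closure of a braid $\beta$ on $m$ strands, and let $\beta$ act by monodromy on the intersection of an adjoint orbit of $\frgl(mn)$ with a nilpotent slice. This affine variety contains a Lagrangian $(\CP^{n-1})^m$. The Floer cohomology of the Lagrangian with its image under $\beta$ is a singly graded link invariant $H_{n,symp}(L)$.

In 2006 Manolescu conjectured that the two theories agree rationally once the bigrading is collapsed \cite[Conjecture 1.1]{Man}. For $n=2$ this was proved by Abouzaid and Smith \cite{AS16,AS19}, whose argument uses an embedding of the slice into a Hilbert scheme. Also for $n=2$, LePage and Shende \cite{LS} identified a different Floer-theoretic invariant, due to Aganagic, with Khovanov homology. For $n\geq 3$ the conjecture has remained open. The evidence for it includes Manolescu's computations for unlinks and the trefoil, and recent work of Alishahi, Hendricks and Mak \cite{AHM}, who show that the symplectic theory over $\FF_2$ has rank-reducing spectral sequences of the same shape as the combinatorial one.

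Our main theorem proves the conjecture, and determines the torsion as well.

\begin{theorem}\label{thm:main}
For every $n\geq 2$, every oriented link $L$ and every $k\in\ZZ$, there is an isomorphism
\[
H^k_{n,symp}(L;\ZZ)\cong\bigoplus_{i+j=k}H_n^{i,j}(L;\ZZ).
\]
The same holds with coefficients in any field.
\end{theorem}

In particular Manolescu's groups are algorithmically computable. In the other direction, theorems proved by equivariant Floer theory become theorems about the combinatorial invariant. For example, Theorem~\ref{thm:main} and \cite[Theorem 1.4]{AHM} give the following at once.

\begin{corollary}
If $L$ is a two-periodic link with quotient $\overline L$, then for every $n\geq 2$ there is a spectral sequence from $H_n(L;\FF_2)\otimes\FF_2[\theta,\theta^{-1}]$ to $H_n(\overline L;\FF_2)\otimes\FF_2[\theta,\theta^{-1}]$.
\end{corollary}

The proof of Theorem~\ref{thm:main} passes through a third description of the invariant. Let $G=GL(mn,\CC)$, and let $Q\subset G$ be the parabolic subgroup with $m$ blocks of size $n$. The nilpotent element $e$ at the center of the slice is a generic covector at the base point of $G/Q$. To a braid word $\beta$ we associate in Section~\ref{sec:steps} a $Q$-equivariant complex of sheaves $\cK_\beta$ on $G/Q$, by applying a sequence of Radon transforms to the skyscraper sheaf at the base point. We write $\Phi(\cK_\beta)$ for its microstalk at $e$.

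Let $\widehat\beta$ denote the closure of $\beta$, let $\beta^{+}=\beta$, and let $\beta^{-}$ be the word with all crossings changed. To keep track of gradings, call an integer-valued function $c$ on braid words \emph{additive} if $c(\alpha\beta)=c(\alpha)+c(\beta)-c(\emptyset)$ whenever $\alpha$ represents a pure braid.

\begin{theorem}\label{thm:floer}
Fix $m$ and $n$. There are a sign $\varsigma$ and an additive function $c$ such that, for every braid word $\beta$ on $m$ strands,
\[
H^{*}_{n,symp}(\widehat{\beta^{\varsigma}};\ZZ)\cong H^{*+c(\beta)}\Phi(\cK_\beta).
\]
\end{theorem}

\begin{theorem}\label{thm:foam}
Fix $m$ and $n$. There is an additive function $c$ such that, for every braid word $\beta$ on $m$ strands,
\[
H^{k+c(\beta)}\Phi(\cK_\beta)\cong\bigoplus_{i+j=k}H_n^{i,j}(\widehat\beta;\ZZ).
\]
\end{theorem}

The sign and the total shift are then read off from the trefoil and the unlinks.

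Here is the idea behind Theorem~\ref{thm:floer}. A hyperk\"ahler rotation turns Manolescu's manifold into a symplectic submanifold of the cotangent bundle of a partial flag variety. Near this submanifold the cotangent bundle is its product with a ball. The monodromy extends to the whole cotangent bundle, and up to an error which is small in the Hofer norm it has an explicit generating function. The Floer complex in the slice appears as a narrow action window in a Floer complex in the cotangent bundle. Its cohomology is therefore that of a pair of sublevel sets, and this pair computes a microstalk. No exact triangle is needed, and no formality theorem for a Fukaya category.

The question of formality does arise in Theorem~\ref{thm:foam}, where one must rule out higher differentials in a cube of resolutions. By then it is a question about sheaves on flag varieties, and we answer it at every prime using work of Achar and Riche \cite{AR}.

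\begin{remark}
Several of the ingredients have a history. The description of slices as quiver varieties is due to Nakajima, Maffei and Mirkovi\'c--Vybornov \cite{Nak,Maf,MVy}, and its relevance here is noted in \cite{SS,Man}. We prove the version we need, which allows all chambers and keeps track of the symplectic form. Logarithmic generating functions for standard sheaves go back to Schmid and Vilonen \cite{SV}. Nadler and Zaslow \cite{NZ} used them to build Lagrangians, and pointed out the resulting braid group action on the Fukaya category of the cotangent bundle of a flag variety. Microstalks are expressed as Floer groups in \cite{Jin}. Theorem~\ref{thm:foam} is close in spirit to the constructions of $\frsl(n)$ homology by category $\mathcal O$ \cite{Sus,MS} and by skew Howe duality \cite{CKM,QR}.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} is an isomorphism of graded groups, as in the conjecture. We do not prove that it is natural for link cobordisms. Nor do we compare the differentials in \cite[Theorem 1.1]{AHM} with those of the combinatorial deformation spectral sequence.
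\end{remark}

\subsection*{Conventions}
\begin{itemize}
\item The group $H_n^{i,j}$ has homological degree $i$ and quantum degree $j$. It is defined by the foam evaluation of \cite{RoW}, with the equivariant parameters set to zero. A dot has degree $2$, and $q$ raises degrees by one. If $\sW_2$ is the web which merges and splits two strands, then the negative and positive crossings are $q^n\sW_2\to q^{n-1}\mathbf 1$ and $q^{1-n}\mathbf 1\to q^{-n}\sW_2$, with $\mathbf 1$ in homological degree zero. Rationally, $H_n(L)$ is the group written $\mathcal H_{(n)}(L^!)$ in \cite{Man}.
\item The symplectic form on a cotangent bundle is $\omega=\pm d\theta$, where $\theta$ is the tautological form. The sign is the one for which the Floer complex of the zero section and the graph of $df$ is the Morse cochain complex of $f$.
\item All functors between categories of sheaves are derived.
\end{itemize}

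\subsection*{Organization}
Section~\ref{sec:construction} recalls Manolescu's invariant and shows that it can be computed with any exact K\"ahler form. Section~\ref{sec:rotation} carries out the hyperk\"ahler rotation. Theorem~\ref{thm:floer} is proved in Section~\ref{sec:floer} and Theorem~\ref{thm:foam} in Section~\ref{sec:foam}. Section~\ref{sec:final} combines them to prove Theorem~\ref{thm:main}.

\section{Manolescu's construction and changes of K\"ahler form}\label{sec:construction}

In this section we fix notation for the symplectic theory, following \cite{Man} and \cite[Section 3]{AHM}. We then prove two lemmas which free us from the particular choices in its definition.

\subsection{The slice}\label{sec:slice}
Let $N=mn$, and view $N\times N$ matrices as $m\times m$ arrays of $n\times n$ blocks. Let $e$ be the matrix with identity blocks on the superdiagonal and zeros elsewhere. The slice $\cS$ consists of the matrices which differ from $e$ only in the first block column.

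Let $\fq^-$ be the block lower triangular matrices and $U^-$ the block lower unitriangular group. Conjugation is an isomorphism
\begin{equation}\label{eq:kostant}
U^-\times\cS\to e+\fq^-.
\end{equation}
Indeed, if $\jmath$ is the inclusion of the last block of $\CC^N$, the unique $u\in U^-$ with $u^{-1}Yu\in\cS$ is $(Y^{m-1}\jmath|\cdots|Y\jmath|\jmath)$.

Let $Y\in e+\fq^-$ and $z\in\CC$. Each $v_1\in\CC^n$ is the first block of a unique vector $v$ for which $(z-Y)v$ lies in the last block, and we write $(z-Y)v=\jmath\,\sA_Y(z)v_1$. The matrix polynomial $\sA_Y$ is invariant under $U^-$. Its determinant is the characteristic polynomial of $Y$, and $\ker\sA_Y(z)\cong\ker(z-Y)$. If $Y\in\cS$ has first block column $(Y_1,\dots,Y_m)$, then $\sA_Y(z)=z^m-Y_1z^{m-1}-\dots-Y_m$. Thus $\cS$ is the space of monic matrix polynomials of degree $m$. We will use the map
\[
\Pi\colon\frgl(n)^m\to\cS,\qquad (X_1,\dots,X_m)\mapsto (z-X_m)\cdots(z-X_1).
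\]
The matrix $\Pi(X_1,\dots,X_m)$ is conjugate under $U^-$ to $e+\diag(X_1,\dots,X_m)$.

Write $\tau=(\tau_1,\dots,\tau_{2m})=(\mu_1,\dots,\mu_m,\lambda_1,\dots,\lambda_m)\in\CC^{2m}$. The labels $j\leq m$ are \emph{thick} and have multiplicity $d_j=n-1$. The labels $j>m$ are \emph{thin} and have $d_j=1$. We call $\tau$ \emph{regular} if its entries are distinct. In that case $\cY_\tau\subset\cS$ is the smooth affine variety of semisimple matrices whose $\tau_j$-eigenspace $E_j$ has dimension $d_j$ for each $j$. It has complex dimension $2m(n-1)$, and depends only on the two unordered sets of thick and thin eigenvalues. We write $\cZ_k\subset\frgl(n)$ for the conjugacy class of $\diag(\lambda_k,\mu_k,\dots,\mu_k)$, so that $\Pi$ maps $\prod_k\cZ_k$ into $\cY_\tau$.

\subsection{The link invariant}\label{sec:invariant}
Manolescu uses the form $-dd^c\psi$, where $\psi$ is an exhausting strictly plurisubharmonic function on $\cS$. The critical points of $\psi|_{\cY_\tau}$ stay bounded as $\tau$ ranges over a compact set of regular values. Let $\hY_\tau$ be the Liouville completion of a large sublevel set. Rescaled parallel transport identifies these completions along paths.

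A crossingless matching $\mathfrak m$ of the thin with the thick eigenvalues determines an isotopy class of Lagrangians $\cL_{\mathfrak m}\cong(\CP^{n-1})^m$, compatibly with parallel transport. We need only one further property of it. Fix distinct numbers $\zeta_1,\dots,\zeta_m$ and put $Y^\zeta=\Pi(\zeta_1I,\dots,\zeta_mI)$. Suppose that
\begin{equation}\label{eq:collapse}
\mu_k=\zeta_k+z_k,\qquad\lambda_k=\zeta_k-(n-1)z_k,
\end{equation}
and that $\mathfrak m$ consists of the straight segments $[\lambda_k,\mu_k]$. Then, when the $z_k$ are small, $\cL_{\mathfrak m}$ is represented by a product of vanishing projective spaces, and so by a Lagrangian in any prescribed neighborhood of $Y^\zeta$. See \cite[Lemmas 4.12 and 7.4]{Man} and \cite[Section 3.4]{AHM}.

Choose a disk which contains the thin eigenvalues and no thick ones, and which meets each arc of $\mathfrak m$ in an initial segment. A braid $\beta$ moves the thin eigenvalues in this disk, with monodromy $h_\beta$. If $w$ is its writhe, then
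\[
H^*_{n,symp}(\widehat\beta)=\HF^{*+(n-1)(m+w)}(\cL_{\mathfrak m},h_\beta\cL_{\mathfrak m}).
\]
The grading of the second Lagrangian is transported from the first. For odd $n$ the Lagrangians are only relatively spin. The background class is
\[
\fw=n\sum_{j>m}w_2(E_j)=n\sum_{j\leq m}w_2(E_j).
\]
All the Lagrangians in this paper are simply connected. They are therefore exact and admit gradings, and their relative spin structures are unique.

\subsection{Changing the K\"ahler form}
By a \emph{K\"ahler Lagrangian} in $\cY_\tau$ we mean an exact K\"ahler form on $\cY_\tau$ together with a closed simply connected Lagrangian $\cL$ for this form, such that $w_2(\cL)=\fw|_{\cL}$. No condition is imposed at infinity. In a smooth family of K\"ahler Lagrangians we require the forms to have smoothly varying primitives.

\begin{lemma}\label{lem:kahler}
A K\"ahler Lagrangian determines an isotopy class of Lagrangians in $\hY_\tau$. The classes of a smooth family over a path, possibly constant, are related by parallel transport. If two K\"ahler Lagrangians have the same form, then their Floer cohomology, defined using the complex structure of $\cY_\tau$ outside a compact set, is that of their classes.
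\end{lemma}

\begin{proof}
Let $\vartheta$ range over a compact convex family of primitives of K\"ahler forms, containing $-d^c\psi$ and the given primitives. Take $R$ so large that $\{\psi<R\}$ contains the Lagrangians and the critical points of $\psi$. Let $\chi$ be a convex function which vanishes on $(-\infty,R]$ and is linear of slope $C$ near $R+1$. Then $\vartheta-d^c\chi(\psi)$ is a primitive of a K\"ahler form, and near $\{\psi=R+1\}$ it equals $C(-d^c\psi+C^{-1}\vartheta)$. So for large $C$ all these forms make $\{\psi\leq R+1\}$ a Liouville domain. Moser's argument identifies the completions with $\hY_\tau$.

The choices form a connected set and can be made uniformly over a compact path. This gives the first two claims. For the last one, the modification does not affect $\{\psi\leq R\}$, and the maximum principle keeps Floer strips in that set.
\end{proof}

The next lemma lets us recognize $\cL_{\mathfrak m}$ from its position alone.

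\begin{lemma}\label{lem:local}
There is an open ball $\mathbb B\subset\cS$ around $Y^\zeta$ with the following property. If $\tau$ is as in \eqref{eq:collapse} with the $z_k$ small and nonzero, then any two K\"ahler Lagrangians contained in $\cY_\tau\cap\mathbb B$ are isomorphic up to shift in the Fukaya category of $\hY_\tau$ over $\ZZ$.
\end{lemma}

\begin{proof}
By Lagrange interpolation, $\Pi$ is a local biholomorphism at $(\zeta_1I,\dots,\zeta_mI)$. Let $\Pi^{-1}$ be its local inverse. Choose $\mathbb B$ so small that $\Pi^{-1}$ takes all smaller concentric balls to strictly convex sets, on which the spectrum of $X_k$ is close to $\zeta_k$. For $z$ near $\zeta_k$ all the factors other than $z-X_k$ are invertible. Hence $\Pi^{-1}$ identifies $\cY_\tau\cap\mathbb B$ with $\prod\cZ_k\cap\Pi^{-1}\mathbb B$, and matches the eigenbundles.

Let $\rho=|Y-Y^\zeta|^2$. Choose a regular sublevel set $D\subset\cY_\tau\cap\mathbb B$ of $\rho$ with both Lagrangians in its interior. As in the previous proof, add a term $-d^c\chi(\rho)$ to both primitives, vanishing near the Lagrangians, so that $D$ is a Liouville domain for every convex combination of these two forms and $-d^c\rho$. Moser's argument and the backward Liouville flow now deform both Lagrangians, inside $D$, to Lagrangians for $-dd^c\rho$. By Lemma~\ref{lem:kahler} their classes have not changed. An inclusion of Liouville domains is fully faithful on closed exact Lagrangians, so it suffices to find an isomorphism in $D$.

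By convexity, $\Pi^{-1}D$ is a sublevel set of a complete exhausting strictly plurisubharmonic function on $\prod\cZ_k$. Linear interpolation gives a Liouville homotopy between the two structures on $D$. By \cite{EG}, the symplectic manifold $\prod\cZ_k$ does not depend on the choice of such a function. It is $T^*(\CP^{n-1})^m$ by \cite[Section 3.4.1]{AHM}, and $\fw$ is the pullback of $w_2$ of the base. With this background class, every closed simply connected Lagrangian is isomorphic over $\ZZ$ to a shift of the zero section \cite{Ab}; see also \cite{FSS,Nad}.
\end{proof}

\section{Hyperk\"ahler rotation}\label{sec:rotation}

In this section we replace $\cY_\tau$ by a submanifold of a twisted cotangent bundle, on which the symplectic form is the real part of a holomorphic form.

\subsection{Resolved slices}
An \emph{ordering} is a permutation $o$ of the $2m$ labels. Let $M_o$ be the variety of flags $F$ in $\CC^N$ with $\dim F_i/F_{i-1}=d_{o(i)}$, and write $E_{o(i)}=F_i/F_{i-1}$. For any $\tau\in\CC^{2m}$ let
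\[
X^o_\tau=\{(F,Y)\in M_o\times\frgl(N): (Y-\tau_{o(i)})F_i\subset F_{i-1}\text{ for all }i\},\qquad
\tY^o_\tau=\{(F,Y)\in X^o_\tau:Y\in\cS\}.
\]
The twisted cotangent bundle $X^o_\tau$ has a holomorphic symplectic form $\Omega$, with proper moment map $(F,Y)\mapsto Y$. For regular $\tau$ it is an adjoint orbit with its Kirillov form, and $\tY^o_\tau=\cY_\tau$. For $\tau=0$ it is $T^*M_o$. By \eqref{eq:kostant}, $\tY^o_\tau$ is the reduction of $X^o_\tau$ by $U^-$ at the character $e$, so $\Omega$ restricts to a symplectic form on it. The $\tY^o_\tau$ form a differentiable fibre bundle over $\CC^{2m}$ \cite[Section 2]{Man}. The fibre $\tY^o_0$ retracts onto the Spaltenstein variety $\{Y=e\}$, which is connected and paved by affine spaces \cite{BO}.

Suppose that $o'$ is obtained from $o$ by exchanging two adjacent labels $j=o(i)$ and $j'=o(i+1)$, and that $\tau_j\neq\tau_{j'}$. Then $Y$ has two complementary eigenspaces on $F_{i+1}/F_{i-1}$, one of which is $F_i/F_{i-1}$. Replacing it by the other defines the \emph{flop}
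\[
\mathsf r\colon X^o_\tau\to X^{o'}_\tau.
\]
This is an isomorphism which preserves $\Omega$ and $Y$.

Now let $\tau=\nu$ be real. Fix an orthogonal decomposition $\CC^N=\bigoplus_j\CC^{d_j}$, and put $K=U(N)$ and $K_0=\prod_jU(d_j)$. Then $M_o=K/K_0$ and $X^o_\nu=K\times_{K_0}(\nu+\fn_o)$. Here $\nu$ is viewed as a diagonal matrix, and $\fn_o$ consists of the matrices which are strictly block upper triangular for the ordering $o$. In terms of $[g,Y_0]\in K\times_{K_0}(\nu+\fn_o)$, a primitive of $\re\Omega$ is
\[
\theta=\re\tr(Y_0\,g^{-1}dg).
\]
Since $\re\tr(\nu\xi)=0$ for skew-Hermitian $\xi$, the map
\[
\iota_\nu\colon X^o_\nu\to T^*M_o,\qquad[g,Y_0]\mapsto[g,Y_0-\nu]
\]
preserves $\theta$. It moves $Y$ by the norm of the matrix $\nu$. From now on $X^o_\nu$ and $\tY^o_\nu$ carry the real symplectic form $\omega=\pm d\theta$.

\subsection{Quiver varieties}
Let $V_i=\CC^{\min(i,2m-i)}$ for $0\leq i\leq 2m$. Consider linear maps $\alpha_i\colon V_i\to V_{i+1}$, $\bar\alpha_i\colon V_{i+1}\to V_i$, $a\colon V_m\to\CC^n$ and $b\colon\CC^n\to V_m$. They form a quaternionic vector space with an action of $\prod U(V_i)$. For $\tau\in\CC^{2m}$ and $\eta\in\RR^{2m}$, let $\fM(\tau,\eta)$ be the hyperk\"ahler quotient with complex moment map equations
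\begin{equation}\label{eq:adhm}
\tau_i+\alpha_{i-1}\bar\alpha_{i-1}=\tau_{i+1}+\bar\alpha_i\alpha_i+\delta_{im}\,ba,
\end{equation}
and with real moment map at the levels $\eta_{i+1}-\eta_i$.

We use the following facts from \cite[Sections 2--4]{Nak}. Where the points $(\tau_j,\eta_j)\in\CC\times\RR$ are distinct, the action is free and the quotients form a smooth family. For integral $\eta$, the space $\fM(\tau,\eta)$ is a geometric invariant theory quotient of the solution set of \eqref{eq:adhm}, projective over the affine quotient $\fM(\tau,0)$. We fix the sign of the real moment map so that the polarization is $\bigotimes(\det V_i)^{\eta_{i+1}-\eta_i}$. As a holomorphic symplectic manifold, $\fM(\tau,\eta)$ does not change when $\eta$ moves and the points remain distinct.

Put $x=\tau_m+\alpha_{m-1}\bar\alpha_{m-1}$ and $y=\tau_{m+1}+\bar\alpha_m\alpha_m$, so that $x-y=ba$. We map $\fM(\tau,\eta)$ to $\cS$ by
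\[
\sA(z)=\det(z-x)\bigl(1+a(z-x)^{-1}b\bigr).
\]

\begin{lemma}\label{lem:regular}
For regular $\tau$, the map $\sA$ is an isomorphism $\fM(\tau,\eta)\to\cY_\tau$. It identifies $\det V_i$ with $\bigotimes_{j>i}\det E_j$, algebraically in $\tau$. It identifies the holomorphic symplectic forms up to a sign independent of $\tau$.
\end{lemma}

\begin{proof}
By induction along the two halves of the quiver, $x$ has eigenvalues $\mu_k$ and $y$ has eigenvalues $\lambda_k$. For $i\leq m$ the arrows identify $V_i$ with the sum of the eigenlines of $x$ with labels $j\leq i$. For $i\geq m$ they identify it with the sum of the eigenlines of $y$ with labels $j>i$. Thus $\fM(\tau,\eta)$ is the reduction by $GL(V_m)$ of the product of the two adjoint orbits of $x$ and $y$ with the space of pairs $(a,b)$.

If $x=\diag(\mu_k)$, and $a$ has columns $a_k$ and $b$ has rows $b_k$, then
\[
\frac{\sA(z)}{\prod_k(z-\mu_k)}=1+\sum_k\frac{a_kb_k}{z-\mu_k},\qquad
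\det\sA(z)=\det(z-y)\prod_k(z-\mu_k)^{n-1}.
\]
It follows that $\sA(\mu_k)$ has rank exactly one and that $\sA\in\cY_\tau$. Conversely, partial fractions recover $(a,b)$ from a point of $\cY_\tau$, uniquely up to the diagonal torus. The $\mu_k$-eigenline of $x$ maps under $a$ onto the image of $\sA(\mu_k)$, which is isomorphic to $\CC^n/E_k\cong(\det E_k)^{-1}$. The $\lambda_k$-eigenline of $y$ maps under $a$ onto $\ker\sA(\lambda_k)\cong E_{m+k}$. Since $\bigotimes_j\det E_j$ is trivial, this gives the formula for $\det V_i$.

To compare the forms, pull them back by $\Pi\colon\prod\cZ_k\to\cY_\tau$. On the slice side, \eqref{eq:kostant} allows us to use $e+\diag(X_k)$ in place of $\Pi(X)$. The $X_k$ have disjoint spectra, so these matrices lie in one orbit of the block upper triangular group. On that orbit the Kirillov form depends only on the diagonal blocks. Hence $\Pi^*\Omega$ is the sum of the Kirillov forms of the $\cZ_k$. In particular $\Pi$ is dominant.

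On the quiver side, write $X_k=\mu_k-a_kb_k$ with $b_ka_k=\mu_k-\lambda_k$. Let $x$ be the sum of $\diag(\mu_k)$ and the strictly lower triangular part of $ba$. Then $y=x-ba$ is upper triangular with diagonal entries $\lambda_k$. Expanding $(z-x)^{-1}$ gives $\sA(z)=(z-X_m)\cdots(z-X_1)$. Here $x$ and $y$ move in Lagrangian submanifolds of their orbits, so the form pulls back to $\pm\sum\tr(da_k\wedge db_k)$. Up to sign, this is again the sum of the Kirillov forms.
\end{proof}

\begin{lemma}\label{lem:closed}
Suppose that a solution of \eqref{eq:adhm} has closed orbit under $\prod GL(V_i)$, and that $a(z-x)^{-1}b=0$. Then $a=b=0$. If also $\tau=0$, then the solution is zero.
\end{lemma}

\begin{proof}
By \eqref{eq:adhm}, each loop in the arrows $\alpha_i,\bar\alpha_i$ based at $V_m$ is a polynomial in $x$ and $y=x-ba$. So $a$ vanishes on the subrepresentation generated by the image of $b$. Scale this subrepresentation by $t$ and a complement by $t^{-1}$. As $t\to0$ we obtain a limit with $a=b=0$, which lies in the same orbit. If $\tau=0$, what remains is a semisimple module over the preprojective algebra of a Dynkin quiver, and all arrows act on such a module by zero.
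\end{proof}

All our maps are homogeneous, so Lemma~\ref{lem:closed} has two consequences. The total space of the affine quotients is finite over $\cS\times\CC^{2m}$. Also, a set of solutions of the real and complex moment map equations is bounded as soon as $\tau$, $\eta$ and $\sA$ are bounded on it.

\begin{lemma}\label{lem:chamber}
If $\eta_{o(1)}<\dots<\eta_{o(2m)}$, then the isomorphisms of Lemma~\ref{lem:regular} extend to an isomorphism of families $\fM(\tau,\eta)\cong\tY^o_\tau$ over $\CC^{2m}$. The statements about line bundles and symplectic forms continue to hold.
\end{lemma}

\begin{proof}
We may take $\eta$ integral. Both total spaces are smooth and irreducible, have trivial canonical bundle, and are projective over the affine space $\cS\times\CC^{2m}$. They are birational over it, so they are isomorphic in codimension one \cite[Theorem 3.52]{KM}.

In $\bigcup_\tau\tY^o_\tau$, the complement of the regular locus is the union of the divisors $\{\tau_j=\tau_{j'}\}$, which are irreducible and principal. So the isomorphisms of line bundles in Lemma~\ref{lem:regular} extend in codimension one. The polarization of the quiver variety thus corresponds to $\bigotimes_j(\det E_j)^{\eta_j}$, which is ample on $M_o$. Both spaces are therefore the Proj of the same section ring. The forms agree by continuity.
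\end{proof}

\subsection{The rotated fibres and Lagrangians}

\begin{proposition}\label{prop:rotate}
Let $\nu,\eta\in\RR^{2m}$ be such that $\nu+\sqrt{-1}\eta$ is regular, and let $\eta$ be nondecreasing along $o$. For a sign $\pm$ independent of these data, there is a diffeomorphism
\[
\tY^o_\nu\to\cY_{\nu\pm\sqrt{-1}\eta}
\]
which takes $\omega$ to a K\"ahler form and $w_2(M_o)$ to $\fw$. It depends smoothly on $(\nu,\eta)$. If $\eta_{o(i)}=\eta_{o(i+1)}$, then the diffeomorphisms for the two orderings of these labels differ by the flop.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:chamber} identifies $\tY^o_\nu$ with $\fM(\nu,\eta)$, since a small change of $\eta$ does not affect this complex manifold. On a wall, the two identifications differ by the flop, because this is so for all nearby regular values of the complex parameter.

The unit quaternions act on the space of arrows, rotating the three symplectic forms together with the parameters $(\re\tau,\operatorname{Im}\tau,\eta)$. The moment map of the K\"ahler form has level $\eta$, and that of $\re\Omega$ has level $\pm\operatorname{Im}\tau$. A quarter turn about the first axis therefore gives a diffeomorphism $\fM(\nu,\eta)\to\fM(\nu\pm\sqrt{-1}\eta,0)$. For one of the two quarter turns it takes $\omega$ to the K\"ahler form. The target is $\cY_{\nu\pm\sqrt{-1}\eta}$ by Lemma~\ref{lem:regular}.

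The rotation preserves the topological bundle $V_m$. On both sides $\fw=nw_2(V_m)$, and
\[
w_2(M_o)=\sum_j(N-d_j)w_2(E_j)=\sum_jd_jw_2(E_j)=\fw,
\]
because $\sum_jw_2(E_j)=0$.
\end{proof}

Unless we say otherwise, we use $\eta_{o(i)}=i$ for the ordering $o$. Thus $\tY^o_0$ is identified with the fibre over a configuration on the imaginary axis.

Let $Q\subset G=GL(N,\CC)$ be the block upper triangular group. The points of $G/Q$ are flags $W$ with $\dim W_k=kn$, and the base point $W^0$ is given by $W^0_k=\ker e^k$. Call $o$ \emph{alternating} if the labels $o(1),o(3),\dots$ are thin and the others are thick. There is then a projection $\varpi\colon M_o\to G/Q$, given by $W_k=F_{2k}$. We put
\[
\cL^o=\varpi^{-1}(W^0)\times\{e\}\subset\tY^o_0.
\]
This is a complex submanifold isomorphic to $(\CP^{n-1})^m$. It has no holomorphic two-forms, so it is Lagrangian.

\begin{proposition}\label{prop:matching}
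Let $o$ be alternating, and let $\mathfrak m$ join the eigenvalues labelled $o(2k-1)$ and $o(2k)$ by straight segments. Then the K\"ahler Lagrangian $\cL^o$ is isomorphic to a shift of $\cL_{\mathfrak m}$.
\end{proposition}

\begin{proof}
For $t\in[0,1]$, let $\nu^t$ take the value $tk$ on the $k$th pair of labels, and let $Y^t=\Pi(tI,2tI,\dots,mtI)$. This is the tensor product of an $m\times m$ companion matrix with $I$. So the subspaces $W^t_k=\ker\prod_{l\leq k}(Y^t-tl)$ have dimension $kn$ for every $t$. Then $\varpi^{-1}(W^t)\times\{Y^t\}$ is a smooth family of Lagrangians in $\tY^o_{\nu^t}$, starting at $\cL^o$.

At $t=1$ we can move $\eta$ freely, provided we keep the order within each pair. This changes neither the symplectic manifold $\fM(\nu^1,\eta)$ nor the Lagrangian. Let $\eta\to0$ in such a way that the rotated configuration has the form \eqref{eq:collapse} with $\zeta_k=k$, after relabelling. The segments of $\mathfrak m$ remain disjoint throughout. By Lemmas~\ref{lem:kahler} and~\ref{lem:local}, it suffices to show that the rotated Lagrangian converges to the point $Y^\zeta$.

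Represent points of the Lagrangian by solutions of the moment map equations. These are bounded as $\eta\to0$, since $\sA=Y^1$ on all of them. Any limit has real moment map zero, and hence closed orbit. It satisfies $a(z-x)^{-1}b=0$, so $a=b=0$ by Lemma~\ref{lem:closed}. This condition is invariant under the quaternions. The rotated limit therefore has $\sA(z)=\det(z-x)I=\prod_k(z-k)I$, as required.
\end{proof}

\section{From Floer cohomology to sheaves}\label{sec:floer}

In this section we prove Theorem~\ref{thm:floer}.

\subsection{Braids and Radon transforms}\label{sec:steps}
A \emph{step} consists of an ordering $o$, a position $i$ such that at least one of $j=o(i)$ and $j'=o(i+1)$ is thin, and a sign $s$. It leads to the ordering $o'$ in which $j$ and $j'$ are exchanged. Given $\epsilon>0$, a step defines a path of parameters $(\nu,\eta)$ in three stages. Starting from $\nu=0$, move $\nu_j$ to $s\epsilon$. Then exchange $\eta_j$ and $\eta_{j'}$ linearly. Finally return $\nu_j$ to $0$. The configuration $\nu\pm\sqrt{-1}\eta$ undergoes a half twist of sign $\varsigma s$, where $\varsigma$ is the same for all steps.

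Let $\cR\subset M_o\times M_{o'}$ be the set of pairs $(F,F')$ with $F_l=F'_l$ for $l\neq i$ and $F_i\cap F_i'=F_{i-1}$. Denote its projections by $p_1$ and $p_2$. The \emph{Radon transform} of the step is $T=p_{1*}p_2^*$ if $s=+$, and $T=p_{1!}p_2^*$ if $s=-$.

Fix an alternating ordering $o_0$. To a braid word $\beta$ on $m$ strands we associate the following sequence of steps.
\begin{enumerate}
\item A fixed shortest sequence of positive steps brings the thin labels to the first $m$ positions.
\item Each letter $\sigma_i^{\pm1}$ of $\beta$ contributes a step at position $i$ with sign $\pm$.
\item Negative steps, at the positions of (1) in reverse order, restore an alternating ordering.
\end{enumerate}
Number the steps $1,\dots,\ell$, with signs $s_l$, transforms $T_l$ and final ordering $o_\ell$. In (1) and (3) the thin points always pass on the same side of the thick ones. So the resulting loop of configurations, with the matching of Proposition~\ref{prop:matching}, is the one used in Section~\ref{sec:invariant} for the braid $\beta^\varsigma$. Let $\delta$ be the skyscraper sheaf at $W^0$, and set
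\[
\cK_\beta=\varpi_*T_1\cdots T_\ell\,\varpi^*\delta.
\]
This complex is $Q$-equivariant.

Identify $T^*(G/Q)$ with the set of pairs $(W,Y)$ such that $YW_k\subset W_{k-1}$ for all $k$, using the real part of the trace form. Let $h\colon G/Q\to\RR$ be a smooth function with $h(W^0)=0$ and $dh(W^0)=e$, which is the real part of a holomorphic function near $W^0$. The \emph{microstalk} of a complex $\cF$ is
\[
\Phi(\cF)=(\Gamma_{\{h\geq0\}}\cF)_{W^0}.
\]

Let $\Lambda$ be the union of the conormal bundles of the $Q$-orbits. It consists of the $(W,Y)$ which also satisfy $YW^0_k\subset W^0_{k-1}$. If $Y$ is close to $e$, these conditions force $W_k=\ker Y^k=W^0_k$. Hence $(W^0,e)$ is an isolated point of the intersection of $\Lambda$ with the graph of $dh$. We can add a small constant to $h$ outside a neighborhood of $W^0$ without creating new intersections. By Sard's theorem and compactness, we may thus assume that $|h|>4\kappa$ at all the other intersection points, for some $\kappa>0$. The microlocal Morse lemma \cite[Section 5.4]{KS} then gives
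\begin{equation}\label{eq:morse}
H^*_c(\{a<h\leq b\};\cK_\beta)\cong H^*\Phi(\cK_\beta)\qquad\text{for }-3\kappa\leq a<0<b\leq3\kappa,
\end{equation}
compatibly with the natural maps between different intervals.

\subsection{Generating functions}
Fix a step, and let $\nu(t)$ have $j$th entry $t$ and all other entries zero. Define
\[
\phi=\iota_{\nu(s\epsilon)}\circ\mathsf r\circ\iota_{\nu(s\epsilon)}^{-1}\colon T^*M_o\to T^*M_{o'}.
\]
Let $\mathsf V=\Hom(\CC^{d_{j'}},\CC^{d_j})$. Its elements have rank at most one, and $K_0$ acts transitively on its spheres. For $v\in\mathsf V$ put $\gamma(v)=\exp(v-v^*)\in K$ and $\hat v=v/|v|$. If $|v|<\pi/2$, then $\gamma(v)$ takes $\CC^{d_{j'}}$ to the graph of $\tan|v|\,\hat v$. Hence
\[
\cR=\{(gK_0,g\gamma(v)K_0):|v|<\pi/2\},
\]
and $|v|$ is a well-defined function on $\cR$.

\begin{lemma}\label{lem:gf}
The symplectomorphism $\phi$ preserves the zero section. Its graph is the conormal bundle of $\cR$ translated by the differential of $-s\epsilon\log\cos|v|$. This function is a primitive of $\phi^*\theta-\theta$, and it is $O(\epsilon|\log\epsilon|)$ on any fixed bounded subset of $T^*M_o$.
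\end{lemma}

\begin{proof}
Let $[g,Y_0]\in X^o_{\nu(s\epsilon)}$, and let $u\in\mathsf V$ be the corresponding block of $Y_0$. On $F_{i+1}/F_{i-1}$ the matrix $Y_0$ acts by $\left(\begin{smallmatrix}s\epsilon&u\\0&0\end{smallmatrix}\right)$, whose kernel is the graph of $-u/s\epsilon$. So
\[
\mathsf r[g,Y_0]=[g\gamma,\gamma^{-1}Y_0\gamma],\qquad\text{where }\gamma=\gamma(v)\text{ and }u=-s\epsilon\tan|v|\,\hat v.
\]
On the zero section $v=0$, which gives the first claim. The formula also gives
\[
\mathsf r^*\theta-\theta=\re\tr(Y_0\,d\gamma\,\gamma^{-1}).
\]
If $v$ varies along its sphere, then $d\gamma\,\gamma^{-1}=\xi-\gamma\xi\gamma^{-1}$ for some $\xi$ in the Lie algebra of $K_0$. This contributes zero, since the diagonal blocks of $Y_0$ and of $\gamma^{-1}Y_0\gamma$ are real scalars. If $v$ varies radially, then $d\gamma\,\gamma^{-1}=(\hat v-\hat v^*)\,d|v|$, which contributes $s\epsilon\tan|v|\,d|v|$. Therefore $\phi^*\theta-\theta=d(-s\epsilon\log\cos|v|)$.

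The graph of $\phi$ submerses onto $\cR$, so this identity places it inside the translated conormal bundle. It is closed and has the same dimension, so the two are equal. The estimate follows from $\tan|v|=|u|/\epsilon$.
\end{proof}

Let $\Gamma\subset T^*M_{o_0}$ be the graph of $d(h\circ\varpi)$, and let $Z=\varpi^{-1}(W^0)\subset M_{o_\ell}$. On the bundle $K\times_{K_0}\bigoplus_l\mathsf V_l$ over $M_{o_\ell}$, define a map to $G/Q$ by
\[
\ev[g;v_1,\dots,v_\ell]=\varpi\bigl(g\,\gamma(v_\ell)^{-1}\cdots\gamma(v_1)^{-1}K_0\bigr).
\]
By Lemma~\ref{lem:gf} and induction on $\ell$, the Lagrangian $\phi_\ell\cdots\phi_1(\Gamma)$ is Hamiltonian isotopic to the zero section, and has the generating function
\[
S_\epsilon=h\circ\ev-\epsilon\sum_ls_l\log\cos|v_l|,\qquad|v_l|<\pi/2.
\]
Change variables radially so that $-\log\cos|v_l|=|w_l|^2$. Then $S_\epsilon$ differs from $\epsilon\sum s_l|w_l|^2$ by a function which is bounded together with its first derivatives. Thus it is quadratic at infinity.

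We write $\HF_{(a,b]}$ for Floer cohomology in an action window. A Lagrangian which is Hamiltonian isotopic to the zero section inherits a grading from it, which we call \emph{normalized}. The following result is due to Viterbo \cite{Vit} and Milinkovi\'c--Oh \cite{MO}. We include an argument which accounts for signs.

\begin{proposition}\label{prop:viterbo}
Let $Z\subset M$ be closed simply connected manifolds. Let $\cL\subset T^*M$ be Hamiltonian isotopic to the zero section, and let $S$ be a generating function for it which is quadratic at infinity of index $d$. Give $\cL$ its normalized grading and the primitive defined by $S$, and let $S_Z$ be the restriction of $S$ over $Z$. With the background class $w_2(M)$ and integer coefficients,
\[
\HF^*_{(a,b]}(N^*Z,\cL)\cong H^{*+d}(\{S_Z\leq b\},\{S_Z\leq a\}),
\]
compatibly with the natural maps between different intervals.
\end{proposition}

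\begin{proof}
We may assume that the intersections are transverse. After stabilizing and cutting off, we may also assume that $S$ is defined on $M\times\RR^r$ and is a quadratic form outside a compact set. The filtered Floer complex of $N^*Z\times\RR^r$ and the graph of $dS$ computes the filtered Morse cohomology of $S_Z$ \cite{Fl,Poz}. The signs agree up to a rank one local system on $Z\times\RR^r$, which is trivial.

Apply the map $(\xi,\xi^*)\mapsto(t\xi,t^{-1}\xi^*)$ of $T^*\RR^r$. It preserves $\theta$, the first Lagrangian, and all actions. Since $0$ is a regular value of the fibre derivative of $S$, the image of the graph converges smoothly on compact sets to $\cL\times T_0^*\RR^r$ as $t\to0$. Use a regular product almost complex structure. Energies are bounded, so the monotonicity lemma confines Floer strips to one compact set for all small $t$. By compactness and regularity, the complex for small $t$ is that of the product pair, which is that of $(N^*Z,\cL)$. This includes the signs, since relative spin structures are unique. The degree shift is found by taking the interval to be all of $\RR$.
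\end{proof}

Two families of groups indexed by intervals are \emph{$r$-interleaved} if there are compatible maps in both directions which lower both endpoints by $r$, and whose composites are the natural maps.

\begin{lemma}\label{lem:sublevel}
Let $S$ be the restriction of $S_\epsilon$ over $Z$. The groups $H^*(\{S\leq b\},\{S\leq a\})$ and $H^*_c(\{a<h\leq b\};\cK_\beta)$ are $r$-interleaved, where $r\to0$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
For $t\leq\pi/2$, let $\mathbf E_t$ be the set of points over $Z$ with $|v_l|\leq t$ for the positive steps and $|v_l|<t$ for the negative steps. The correspondence $\cR$ is the interior of a closed ball bundle over $M_{o'}$, so $p_{1*}p_2^*$ may be computed on that compact bundle. Proper base change then gives $\ev_!\ZZ_{\mathbf E_{\pi/2}}=\cK_\beta$. Hence
\begin{equation}\label{eq:push}
H^*_c(\{a<h\leq b\};\cK_\beta)=H^*_c(\mathbf E_{\pi/2}\cap\{a<h\circ\ev\leq b\}).
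\end{equation}

Let $C$ bound the radial derivatives of $h\circ\ev$, and define $t$ by $\epsilon\tan t=2C$. Wherever $\epsilon\tan|v_l|>C$, the radial derivative of $S$ in $v_l$ has sign $s_l$. We may therefore retract the sublevel sets of $S$ into the region where $|v_l|\leq t$ for all positive steps. Within this region, let $A$ be the closed set where $|v_l|\geq t$ for some negative step. Pushing the large negative coordinates outward decreases $S$ to $-\infty$ on $A$, so $A\cap\{S\leq a\}\to A\cap\{S\leq b\}$ is a homotopy equivalence. By excision,
\[
H^*(\{S\leq b\},\{S\leq a\})\cong H^*_c(\mathbf E_t\cap\{a<S\leq b\}).
\]
On $\mathbf E_t$ we have $|S-h\circ\ev|=O(\epsilon|\log\epsilon|)$. Radial scaling is a homeomorphism $\mathbf E_t\to\mathbf E_{\pi/2}$ which changes $h\circ\ev$ by $O(\epsilon)$. Comparing sublevel sets with those in \eqref{eq:push} proves the lemma.
\end{proof}

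\subsection{A product neighborhood of the slice}
The maps $\iota_\nu$ do not preserve the slice, so $\phi$ does not restrict to the monodromy. We now correct it by a small Hamiltonian.

Regard $\frgl(N)$ as a real Poisson manifold. Weinstein's splitting theorem \cite{Wei} identifies a neighborhood of $e$ with $\cS'\times\Delta$, where $\cS'$ is a neighborhood of $e$ in $\cS$ and $\Delta$ is a Darboux ball in the orbit of $e$. Pull back the Darboux coordinates to $X^o_\nu$ by the moment map. Their Hamiltonian vector fields commute. Their flows cover the translations of $\Delta$, and exist because the moment map is proper. They give a symplectomorphism
\begin{equation}\label{eq:box}
\{(F,Y)\in X^o_\nu:Y\in\cS'\times\Delta\}\cong\{(F,Y)\in\tY^o_\nu:Y\in\cS'\}\times\Delta,
\end{equation}
which is smooth in $\nu$. Since the flop preserves $\omega$ and $Y$, it takes the form $\mathsf r\times\mathrm{id}$ in these coordinates. We call a subset of $T^*M_o$ of the form \eqref{eq:box} a \emph{box}, and we allow ourselves to shrink $\cS'$ and $\Delta$ finitely many times, independently of $\epsilon$.

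\begin{lemma}\label{lem:product}
For a suitable choice of Darboux coordinates there are transverse linear Lagrangians $\Delta_0,\Delta_1\subset\Delta$ such that, in the boxes, $N^*Z=\cL^{o_\ell}\times\Delta_0$ and $\Gamma=\cL^{o_0}\times\Delta_1$.
\end{lemma}

\begin{proof}
Let $o$ be alternating. The subbundle $\varpi^*T^*(G/Q)\subset T^*M_o$ is $G$-invariant, so it is preserved by the flows above. Its moment image is the closure of the orbit of $e$, which meets $\cS'$ only in $e$. Its fibre over $e$ is $\cL^o$. So it meets the box in $\cL^o\times\Delta$. The moment map of $T^*(G/Q)$ is an isomorphism over the orbit of $e$, and thus identifies $\Delta$ with a neighborhood of $(W^0,e)$. Now $N^*Z$ and $\Gamma$ are the preimages of the cotangent fibre at $W^0$ and of the graph of $dh$. These are transverse Lagrangians, so they can be made linear simultaneously.
\end{proof}

Fix a step. On $\bigcup_t\tY^o_{\nu(t)}$, the kernel of $d\theta$ defines a symplectic connection. For small $|t|$, let $P_t$ be its parallel transport from $0$ to $t$, defined on a fixed neighborhood of the Spaltenstein variety. Then $\iota_{\nu(t)}\circ(P_t\times\mathrm{id})$ is an isotopy of symplectic embeddings of a box into $T^*M_o$, starting at the inclusion. The Spaltenstein variety has $H^1=0$. So, after shrinking the box, this isotopy extends to a compactly supported Hamiltonian isotopy $\mathsf g_t$ of $T^*M_o$. Define $P'_t$ and $\mathsf g'_t$ in the same way for $o'$, and put
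\[
\widetilde\phi=(\mathsf g'_{s\epsilon})^{-1}\circ\phi\circ\mathsf g_{s\epsilon}.
\]
This map moves $Y$ by $O(\epsilon)$, uniformly on $T^*M_o$. On a fixed smaller box it is
\begin{equation}\label{eq:monodromy}
\bigl((P'_{s\epsilon})^{-1}\circ\mathsf r\circ P_{s\epsilon}\bigr)\times\mathrm{id}.
\end{equation}

Let $\Gamma_\epsilon=\widetilde\phi_\ell\cdots\widetilde\phi_1(\Gamma)$. Let $\cL_\epsilon\subset\tY^{o_\ell}_0$ be the result of applying the first factors of \eqref{eq:monodromy} successively to $\cL^{o_0}$. Since $Y$ moves by only $O(\epsilon)$, we have $|Y-e|=O(\epsilon)$ on $\cL_\epsilon$, and $\Gamma_\epsilon$ meets a fixed box exactly in $\cL_\epsilon\times\Delta_1$.

\begin{lemma}\label{lem:invariant}
For small $\epsilon$, the group $\HF^*(\cL^{o_\ell},\cL_\epsilon)$ in $\tY^{o_\ell}_0$ is a shift of $H^*_{n,symp}(\widehat{\beta^\varsigma})$.
\end{lemma}

\begin{proof}
During the first and third stages of each step, move the Lagrangian by $P_t$ and $P'_t$. During the second stage keep it fixed, applying the flop when $\eta_j=\eta_{j'}$. By Proposition~\ref{prop:rotate}, this is a piecewise smooth family of K\"ahler Lagrangians from $\cL^{o_0}$ to $\cL_\epsilon$, over the loop of Section~\ref{sec:steps}. Now apply Lemma~\ref{lem:kahler}, and apply Proposition~\ref{prop:matching} to both $o_0$ and $o_\ell$.
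\end{proof}

We give $\Gamma_\epsilon$ the primitive obtained from $h\circ\varpi$ by adding the primitives of Lemma~\ref{lem:gf} and the compactly supported primitives for the Hamiltonian isotopies.

\begin{lemma}\label{lem:window}
For small $\epsilon$, the points of $N^*Z\cap\Gamma_\epsilon$ outside the box have action outside $[-3\kappa,3\kappa]$. The actions of the points inside the box tend to zero with $\epsilon$. Moreover
\[
\HF^*_{(-\kappa,\kappa]}(N^*Z,\Gamma_\epsilon)\cong\HF^*(\cL^{o_\ell},\cL_\epsilon),
\]
where the Lagrangians on the right are graded using the product decompositions.
\end{lemma}

\begin{proof}
An intersection point is the image of a point of $\Gamma$ lying over some $(W,dh(W))$. Its matrix $Y$ is within $O(\epsilon)$ of $dh(W)$, and its action is $h(W)+O(\epsilon|\log\epsilon|)$. Since the point lies in $N^*Z$, we have $YW^0_k\subset W^0_{k-1}$. So as $\epsilon\to0$ the points $(W,dh(W))$ accumulate only on $\Lambda$. The choice of $\kappa$ gives the first claim. Intersection points in the box lie over $0\in\Delta$, so they have $W=W^0$, and this gives the second.

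It follows that the two complexes have the same generators, after a small perturbation of $\cL_\epsilon$, and that the strips in both complexes have area tending to zero. Let $\tY(r)\subset\tY^{o_\ell}_0$ and $\Delta(r)\subset\Delta$ be the subsets lying over balls of radius $r$, in units such that the box contains $\tY(2)\times\Delta(2)$. On the box use a regular product almost complex structure. Take it to be standard on $\Delta$, and outside $\tY(1/2)$ to be the complex structure coming from Proposition~\ref{prop:rotate}. For small $\epsilon$, both $\cL^{o_\ell}$ and $\cL_\epsilon$ lie in $\tY(1/2)$.

Consider a strip in $T^*M_{o_\ell}$ between two of our generators. If it meets $\partial\tY(1)\times\Delta(3/2)$, then it passes through the center of a ball of fixed size which is disjoint from the Lagrangians. The monotonicity lemma then bounds its area below, independently of $\epsilon$. Suppose instead that it avoids this set but leaves $\tY(1)\times\Delta(1)$. Its part in $\tY(1)\times\Delta(3/2)$ then projects to a holomorphic curve in $\Delta(3/2)$ with boundary on $\Delta_0\cup\Delta_1$. This curve is proper away from the origin and runs from the origin to $\partial\Delta(1)$, so monotonicity again bounds the area below.

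Hence for small $\epsilon$ every strip lies in $\tY(1)\times\Delta(1)$. Its projection to $\Delta$ has area zero by Stokes' theorem, and so is constant. The first of the two estimates also shows that all strips for the pair $(\cL^{o_\ell},\cL_\epsilon)$ lie in $\tY(1)$. The moduli spaces are therefore the same. Their orientations agree because $w_2(M_{o_\ell})$ restricts to $\fw$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:floer}}

\begin{proof}[Proof of Theorem~\ref{thm:floer}]
We can write $\widetilde\phi_\ell\cdots\widetilde\phi_1=\mathsf g\circ\phi_\ell\cdots\phi_1$, where $\mathsf g$ is a product of $2\ell$ conjugates of the maps $\mathsf g_{s\epsilon}$ and $(\mathsf g'_{s\epsilon})^{-1}$. Conjugation does not change the supremum norm of a Hamiltonian, so $\mathsf g$ is generated in unit time by a compactly supported Hamiltonian of size $O(\epsilon)$. The filtered Floer groups of $N^*Z$ with $\Gamma_\epsilon$ and with $\phi_\ell\cdots\phi_1(\Gamma)$ are therefore $O(\epsilon)$-interleaved. By Proposition~\ref{prop:viterbo} and Lemma~\ref{lem:sublevel}, the groups
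\[
\HF^*_{(a,b]}(N^*Z,\Gamma_\epsilon)\qquad\text{and}\qquad H_c^{*+d}(\{a<h\leq b\};\cK_\beta),\qquad d=\sum_{s_l=-}\dim_\RR\mathsf V_l,
\]
are $\kappa/10$-interleaved for small $\epsilon$. By Lemma~\ref{lem:window} and \eqref{eq:morse}, the natural maps in both families are isomorphisms while $a$ and $b$ stay within $\kappa/2$ of $-\kappa$ and $\kappa$. So the interleaving maps are isomorphisms there. With Lemmas~\ref{lem:invariant} and~\ref{lem:window}, this proves the theorem up to a shift.

It remains to see that the shift is additive. There are finitely many steps, and we make the choices above once for each of them. The map $\widetilde\phi$ of a step has a graded lift which preserves normalized gradings. By \eqref{eq:monodromy}, this induces a graded lift of its first factor on a connected neighborhood of the Spaltenstein variety. Transport along the path, as in Section~\ref{sec:invariant}, gives a second graded lift. The two differ by an integer which depends only on the step, since it is continuous in $\epsilon$. The index $d$ is also a sum over steps. The shifts in Proposition~\ref{prop:matching} and Lemma~\ref{lem:product} depend only on $o_0$ and $o_\ell$. If $\alpha$ is pure, the sequence of steps for $\alpha\beta$ is that for $\beta$ with the steps for the letters of $\alpha$ inserted, and $o_\ell$ is unchanged. This gives additivity.
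\end{proof}

\section{From sheaves to foams}\label{sec:foam}

In this section we prove Theorem~\ref{thm:foam}. Both sides are finitely generated abelian groups, so it suffices to compare them over $\OO=\ZZ_p$ for every prime $p$. From now on sheaves and foams have coefficients in $\OO$.

\subsection{Parity sheaves and the microstalk}
The $Q$-orbit of $e$ is dense in the cotangent fibre at $W^0$. We may therefore choose a Borel subgroup $B\subset Q$ such that $(W^0,e)$ is not in the closure of the conormal bundle of any $B$-orbit other than $\{W^0\}$. On complexes which are constructible for the $B$-orbits, $\Phi$ is then the stalk of a vanishing cycle complex at an isolated point of its support. It is thus t-exact for the perverse t-structure \cite[Section 10.3]{KS}.

For a parabolic subgroup $P\supset B$, let $f_P\colon G/B\to G/P$ be the projection, and let $\cB_P$ be the constant sheaf on $P/B\subset G/B$. We use the theory of parity sheaves \cite{JMW}. They are preserved by $f_P^*$ and $f_{P*}$. An indecomposable one is determined up to shift by its support, and remains indecomposable when equivariance under $Q$ or $B$ is forgotten \cite[Section 2]{MR}. The $B$-equivariant parity sheaves on $G/B$ form a monoidal category $\mathcal H$ under convolution, and $\cF*\cB_P=f_P^*f_{P*}\cF$. The cohomological shift of parity sheaves is written $\{1\}$.

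\begin{lemma}\label{lem:kill}
Let $\cE$ be an indecomposable $Q$-equivariant parity sheaf on $G/Q$ which is not a shift of $\delta$. Then, $B$-equivariantly, $\cE$ is a summand of $f_{Q*}f_P^*\cE'$, where $P$ has a block of size $n+1$ and $\cE'$ is a parity sheaf on $G/P$. Consequently $\Phi(\cE)=0$.
\end{lemma}

\begin{proof}
The $B$-orbits on $G/Q$ are indexed by ordered partitions $(A_1,\dots,A_m)$ of $\{1,\dots,N\}$ into sets of size $n$. The base point corresponds to the partition into consecutive intervals $I_1,\dots,I_m$. Consider the orbit which is dense in the support of $\cE$. It is open in a $Q$-orbit. This means that if $u<u'$ lie in the same interval $I_r$, then $u'$ does not lie in a later set $A_k$ than $u$.

Write the elements of $A_k$ as $a_{k1}<\dots<a_{kn}$. Suppose that $a_{kr}<a_{k+1,r}$ for all $k$ and $r$. Then $a_{1r},\dots,a_{mr}$ lie in strictly increasing intervals, so $A_k=I_k$, contrary to hypothesis. Hence $a_{kr}>a_{k+1,r}$ for some $k$ and $r$, and
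\[
a_{kn}>\dots>a_{kr}>a_{k+1,r}>\dots>a_{k+1,1}
\]
is a decreasing sequence of length $n+1$. List $A_1,\dots,A_m$ in such a way that this sequence occupies consecutive positions, and let $P$ have these positions as its only nontrivial block. The Schubert variety of the resulting permutation is the preimage of a Schubert variety in $G/P$, and it maps onto the support of $\cE$.

Let $\cE'$ be the parity sheaf with this support in $G/P$. The stalks of $f_{Q*}f_P^*\cE'$ are sums of shifts of stalks of $f_P^*\cE'$, by parity and the Bruhat paving of the fibres. So it has the same support as $\cE$, and contains a shift of $\cE$ as a summand.

If $(W,Y)$ lies in the singular support of $f_{Q*}f_P^*\cE'$, then $Y$ is conjugate into the nilradical of $P$, so $\dim\ker Y\geq n+1$. Since $\dim\ker e=n$, the microstalk vanishes.
\end{proof}

Let $\cG$ be a graded $\OO$-linear functor from $Q$-equivariant parity sheaves on $G/Q$ to graded $\OO$-modules. Call it \emph{admissible} if it kills the sheaves of Lemma~\ref{lem:kill}, and also the positive degree part of $\operatorname{End}^*(\delta)=H_Q^*(\mathrm{pt})$. An example is $H^*\Phi$, which takes $\delta$ to $\OO$. For a bounded complex $C$ of $Q$-equivariant parity sheaves, let $\sM(C)$ be the complex of graded free modules obtained by applying $H^*\Phi$ to each term. Decomposing the terms into indecomposables shows that
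\begin{equation}\label{eq:admissible}
\cG(C)\cong\cG(\delta)\otimes\sM(C)\qquad\text{for every admissible }\cG.
\end{equation}
Indeed, only the scalar matrix entries between copies of $\delta$ survive on either side.

\subsection{Degrading functors}
Let $\sD_P$ be the bounded derived category of sheaves on $G/P$ which are constructible for the $B$-orbits. Let $\sD_P^\mix$ be the bounded homotopy category of the parity sheaves in it. The latter has a homological shift $[1]$ and a twist $\langle1\rangle=\{-1\}[1]$. We use the following results of Achar and Riche, which apply because every prime is good for $GL(N)$.

\begin{theorem}[{\cite[Sections 3--5]{AR}}]\label{thm:AR}
\leavevmode
\begin{enumerate}
\item Each $\sD^\mix_P$ has a bounded perverse t-structure which is stable under $\langle1\rangle$. The heart is generated by the twists of one projective object, and $\sD^\mix_P$ is the bounded homotopy category of the projectives. The functor $f_P^\dagger=f_P^*\{\dim P/B\}$ is t-exact.
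\item There is a t-exact functor $\sv\colon\sD^\mix_B\to\sD_B$ with $\sv\langle1\rangle\cong\sv$, such that $\sv\cE\cong\cE$ for every parity sheaf $\cE$, and such that
\begin{equation}\label{eq:degrade}
\bigoplus_{k\in\ZZ}\Hom(\cF,\cF'\langle k\rangle)\to\Hom(\sv\cF,\sv\cF')
\end{equation}
is an isomorphism for all $\cF$ and $\cF'$.
\end{enumerate}
\end{theorem}

We need a version which is compatible with the projections $f_P$.

\begin{proposition}\label{prop:degrade}
There are t-exact functors $\sv_P\colon\sD^\mix_P\to\sD_P$ with $\sv_P\langle1\rangle\cong\sv_P$, which commute with $f_P^*$, with $f_{P*}$ and with the counit $f_P^*f_{P*}\to\mathrm{id}$. For a parity sheaf $\cE$, the complexes $\sv_P\cE$ and $\cE$ have isomorphic perverse cohomology sheaves.
\end{proposition}

\begin{proof}
Write $f=f_P$. On ordinary perverse sheaves $f^\dagger$ is fully faithful \cite[Section 4.2]{BBD}. Its image is closed under extensions because $H^1(P/B)=0$. The preimages of the $B$-orbits are simply connected, so the image contains the intermediate extensions of all local systems on them. It therefore consists of all perverse sheaves which are constructible for these preimages.

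Let $\cF$ be a mixed perverse sheaf on $G/P$. Then $\sv f^\dagger\cF$ is perverse, and it is built by cones from complexes $\sv f^*\cE\cong f^*\cE$. So it lies in the image of $f^\dagger$. This defines an exact functor $\sv_P$ between the hearts, with $f^\dagger\sv_P\cong\sv f^\dagger$ compatibly with twists.

Extend $\sv_P$ to $\sD_P^\mix$ by applying it to complexes of projectives and totalizing. For the natural enhancements, exact functors on the homotopy category of an additive category, and isomorphisms between them, are determined by their restrictions to that additive category. There are no higher coherences to check, because perverse sheaves have no negative extensions. So the isomorphisms $\sv_P\langle1\rangle\cong\sv_P$ and $f^*\sv_P\cong\sv_Bf^*$ extend compatibly. The functors $\sv_B$ and $\sv$ are t-exact and agree on the heart. This gives the claim about perverse cohomology for $B$, and then for $P$ by full faithfulness of $f^\dagger$. By induction on supports, it follows that the image of $\sv_P$ generates $\sD_P$.

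Let $\Xi_P$ be the map \eqref{eq:degrade} for $\sv_P$, summed over all homological shifts of $\cF'$. The map $\Xi_B$ is an isomorphism on projectives, and hence always. In both $\sD_P$ and $\sD^\mix_P$ we have $f_*f^*\cong\mathrm{id}\otimes H^*(P/B)$ by the Leray--Hirsch theorem. So $f^*$ is split injective on total Hom modules, and multiplies them by the rank of $H^*(P/B)$. From $f^*\Xi_P=\Xi_Bf^*$ we see that $\Xi_P$ is a split injection between isomorphic finitely generated $\OO$-modules. It is therefore an isomorphism.

Finally, adjunction gives a map $\sv_Pf_*\to f_*\sv_B$ which is compatible with the counits. After applying $\Hom(\sv_P\cF,-)$ and using $\Xi_P$ and $\Xi_B$, it becomes the adjunction isomorphism of the mixed categories. Since the objects $\sv_P\cF$ generate, it is an isomorphism.
\end{proof}

The next proposition is the degeneration statement mentioned in the introduction.

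\begin{proposition}\label{prop:collapse}
If $C$ is a bounded complex of $Q$-equivariant parity sheaves on $G/Q$, then
\[
H^k\Phi(\sv_QC)\cong\bigoplus_{i+j=k}H^{i,j}(\sM(C)).
\]
\end{proposition}

\begin{proof}
The heart of $\sD_Q^\mix$ is the category of finitely generated graded right modules over a graded algebra $A$, finite over $\OO$. On it, $\Phi\sv_Q$ is exact and invariant under twisting. So it has the form $-\otimes_AR$ for a finitely generated ungraded module $R$. The Jacobson radical $J$ of $A$ is graded, and exactness gives $\operatorname{Tor}_1^A(A/J,R)=0$. Hence $R$ is projective, and so it is a sum of modules generated by idempotents of degree zero. (For these two facts about gradings, apply \cite{GG} to $A/pA$ and lift idempotents.) Using t-exactness, we obtain a projective object $\cP$ of the heart such that
\[
H^k\Phi(\sv_Q\cF)\cong\bigoplus_{l}\Hom(\cP,\cF\langle l\rangle[k])=\bigoplus_{i+j=k}\Hom(\cP,\cF\{j\}[i])
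\]
for all $\cF\in\sD^\mix_Q$.

By Proposition~\ref{prop:degrade} and the t-exactness of $\Phi$, these groups vanish for the sheaves of Lemma~\ref{lem:kill}. For $\cF=\delta$ they add up to one copy of $\OO$, in degree $k=0$. After twisting $\cP$ we may assume that this copy has $i=j=0$. Thus $\cG=\bigoplus_j\Hom(\cP,-\{j\})$ is admissible, with $\cG(\delta)=\OO$.

Represent $\cP$ by a bounded complex of parity sheaves, and consider the double complex of maps from it to $\bigoplus_jC\{j\}$. Its cohomology in the direction of $\cP$ is concentrated in degree zero, where it equals $\cG(C)$. Hence $\Hom(\cP,C\{j\}[i])=H^{i,j}(\cG(C))$, and \eqref{eq:admissible} finishes the proof.
\end{proof}

\subsection{Foams}
Let $\mathbf{Foam}$ be the graded Karoubi envelope of the category of $\frgl(n)$ webs and foams with $N$ upward strands of label one at each end. Its morphism modules are free of finite rank, so it is a Krull--Schmidt category. Let $\cl$ be the functor which takes a web to the state space of its closure. For a parabolic subgroup $P$, let $\sW_P$ be the web which merges the strands of each block into one edge and splits them again. It is zero if a block is larger than $n$.

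We use the following standard facts.
\begin{enumerate}
\item Webs satisfy the digon and square relations of the MOY calculus as direct sum decompositions. Complexes of knotted webs are invariant, up to homotopy and shift, under Reidemeister moves and fork slides. All of this holds over $\ZZ$ \cite{QR,RoW,ETW}; a summary is given in \cite{Wang}.
\item There is a graded monoidal functor $\mathsf F\colon\mathcal H\to\mathbf{Foam}$. For a minimal parabolic subgroup $P$, it takes $\cB_P\{1\}$ to $\sW_P$, and the two adjunction maps relating $\cB_P$ to the unit object to the zip and unzip foams. It takes the polynomial generators of $H^*_B(\mathrm{pt})$ to dots. These identifications of morphisms hold up to sign.
\end{enumerate}
For (2), recall that $\mathcal H$ is the Karoubi envelope of the diagrammatic category of Elias and Khovanov \cite{EK}, by \cite[Part III]{RiW}. The functor from that category to foams was constructed in \cite{MV}, and is obtained for all $n$ by composing the functors of \cite{MSV} and \cite{QR}. Its formulas are integral, and the relations may be checked rationally because state spaces are torsion free. The diagrammatic category is isomorphic to its monoidal opposite, so we may stack webs in either order.

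\begin{lemma}\label{lem:foam}
For every $P$, the object $\mathsf F(\cB_P)$ is a shift of $\sW_P$. The functor $\cG=\cl\circ\,\mathsf F\circ f_Q^*$ is admissible, and up to shift $\cG(\delta)$ is free of graded rank $([n]!)^m$.
\end{lemma}

\begin{proof}
For the first claim it suffices to treat one block. Let $\sW_k$ merge and split $k$ adjacent strands, and let $\mathsf U$ merge and split the last of these with the next strand. The digon and square relations give
\[
\sW_k\,\mathsf U\,\sW_k\cong[k-1]!\,\bigl(\sW_{k+1}\oplus[k-1]\,\sW_k\bigr).
\]
The self-dual shifts of the corresponding sheaves $\cB_P$ satisfy the same identity in the split Grothendieck ring of $\mathcal H$, which is the Hecke algebra. The claim follows by induction on $k$ and the Krull--Schmidt property.

Thus $\cG(\delta)$ is a shift of $\cl(\sW_Q)$, which has the stated rank. An element of $H^*_Q(\mathrm{pt})$ acts on it by symmetric polynomials on the facets of label $n$. In positive degree these vanish, since the equivariant parameters are zero. Finally let $\cE$, $\cE'$ and $P$ be as in Lemma~\ref{lem:kill}. Then $f_Q^*\cE$ is a summand of $f_P^*\cE'*\cB_Q$, and hence of $f_P^*\cE'*\cB_P*\cB_Q$. Since $\sW_P=0$, we have $\cG(\cE)=0$.
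\end{proof}

\subsection{Proof of Theorem~\ref{thm:foam}}

\begin{proof}[Proof of Theorem~\ref{thm:foam}]
The steps associated to $\beta$ form a braid word on $2m$ strands. Let $\mathbf c$ be the word on $N$ strands obtained by replacing each thick strand by $n-1$ parallel strands. To a negative crossing of $\mathbf c$, with minimal parabolic subgroup $P$, associate the Rouquier complex $\cB_P\to\cB_B$ in degrees $0$ and $1$. To a positive crossing associate its inverse. Let $\mathcal T$ be the convolution of these complexes, starting from the last step, and put
\[
C=f_{Q*}(\cB_Q*\mathcal T).
\]
This is a bounded complex of $Q$-equivariant parity sheaves. We compute the cohomology of $\sM(C)$ in two ways.

First we compare $C$ with $\cK_\beta$. Convolution with $\cB_P\to\cB_B$ is the cocone of the counit $f_P^*f_{P*}\to\mathrm{id}$. On $\sD_B$ this cocone is the negative Radon transform for the corresponding simple reflection, and its inverse is a shift of the positive one. By Proposition~\ref{prop:degrade}, the functor $\sv_B$ commutes on objects with the cocone, and hence with its inverse. So, up to shift, $\sv_B(\cB_Q*\mathcal T)$ is obtained from $f_Q^*\delta$ by the Radon transforms of the letters of $\mathbf c$.

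Now consider one step, and a point $(F,F')\in\cR$. There are canonical isomorphisms $F_i/F_{i-1}\cong F_{i+1}/F_i'$ and $F_i'/F_{i-1}\cong F_{i+1}/F_i$. So a complete flag refining $F$ determines one refining $F'$. This identifies $G/B\times_{M_o}\cR$ with the $G$-orbit in $G/B\times G/B$ of the permutation which exchanges the two blocks. That orbit is the composite of the correspondences for the letters of a reduced word. By base change, pullback to $G/B$ therefore intertwines the transform of the step with the transforms of its cable. Pulling back from $M_{o_0}$ to $G/B$ and pushing forward again tensors a complex with the cohomology of the fibre. We conclude that, up to shift,
\begin{equation}\label{eq:first}
\sv_QC\cong([n-1]!)^m\,\cK_\beta.
\end{equation}

Second, we apply the functor $\cG$ of Lemma~\ref{lem:foam}. Since $f_Q^*C=\cB_Q*\mathcal T*\cB_Q$, the complex $\cG(C)$ is a shift of the complex of the closure of the knotted web $\sW_Q\,\mathbf c\,\sW_Q$. The two copies of $\sW_Q$ are adjacent in the closure, and removing the digons between them gives a factor $([n]!)^m$. Write each remaining splitting of an edge of label $n$ as $n\to(1,n-1)$, followed by a splitting of the edge of label $n-1$. Slide the latter vertices along the cables, and remove the resulting digons. This gives a factor $([n-1]!)^m$.

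In the diagram which remains, the edges of labels $n-1$ and $n$ form $m$ concentric circles. The braid $\beta$ lies outside all of them. At every crossing with one of these circles, the thin strand passes on the same side. The innermost circle has no crossings. It is a digon with oppositely oriented sides of labels $n$ and $n-1$, and such a digon is isomorphic to a single strand of label one. Once it is removed, the thin strands which enter the next circle can be pulled out by Reidemeister II moves, and that circle can be removed in turn. After $m$ such stages we reach the standard diagram of $\widehat\beta$. By \eqref{eq:admissible}, up to shift,
\begin{equation}\label{eq:second}
([n]!)^m\,H(\sM(C))\cong([n]!)^m([n-1]!)^m\,H_n(\widehat\beta;\OO).
\end{equation}

A finitely generated graded $\OO$-module is determined by the graded multiplicities of its cyclic summands, so nonzero graded factors can be cancelled. Proposition~\ref{prop:collapse}, \eqref{eq:first} and \eqref{eq:second} therefore give the isomorphism of the theorem over $\OO$. The shift is independent of $p$. It is a constant plus one contribution for each letter of $\beta$, so it is additive.
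\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

We are left with determining the sign and the shift.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $m\geq2$, and give $H_n$ the total grading $i+j$. By Theorems~\ref{thm:floer} and~\ref{thm:foam}, there is an additive function $c$ with
\[
H^*_{n,symp}(\widehat{\beta^\varsigma})\cong H_n^{*+c(\beta)}(\widehat\beta).
\]
Both theories are link invariants, and both trefoils are closures of braids on $m$ strands. For the left-handed trefoil, Manolescu \cite[Proposition 1.4]{Man} computes
\[
H^*_{n,symp}=H^{*-n+1}(\CP^{n-1})\oplus H^{*-n-1}(UT\CP^{n-1}),
\]
where $UT$ denotes the unit tangent bundle. The rational Poincar\'e polynomial is
\[
t^{n-1}+2(t^{n+1}+t^{n+3}+\dots+t^{3n-3})+(t^{3n}+t^{3n+2}+\dots+t^{5n-4}).
\]
As noted there, this is also the Poincar\'e polynomial of $H_n$ of the left-handed trefoil. For the right-handed trefoil one replaces $t$ by $t^{-1}$, and the result is not a shift of the original. Hence $\varsigma=+$.

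The groups are bounded, and they are nonzero because their Euler characteristic is a power of $n$ up to sign. So $c(\beta)$ is determined by the link $\widehat\beta$. It vanishes on unlinks, where both theories are tensor powers of $H^{*+n-1}(\CP^{n-1})$ \cite{Man}. By additivity, $c$ restricts to a homomorphism on the pure braid group, and this homomorphism is invariant under conjugation by all braids. The pure braid group is generated by the conjugates of $\sigma_1^2$, and
\[
c(\sigma_1^2)=c(\sigma_1)-c(\sigma_1^{-1})=0.
\]
So $c$ vanishes on pure braids, and $c(\beta)$ depends only on the permutation of $\beta$. Every permutation is realized by a conjugate of a product of distinct generators, whose closure is an unlink. Therefore $c=0$.

Finally, both theories are the cohomology of finitely generated free complexes, so the statement over a field follows from the universal coefficient theorem.
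\end{proof}

\end{document}
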